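# A near-linear-in-k approximation for vertex-connectivity survivable network design

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized $O(k\log^6 n)$-approximation for the vertex-connectivity survivable network design problem, where $k$ is the largest requirement. This reduces the dependence on $k$ in the $O(k^3\log n)$ bound of Chuzhoy and Khanna (2009) from cubic to linear. If each pair needs only a $1-\varepsilon$ fraction of its requirement, the cost ratio drops to $O(\varepsilon^{-1}\log^6 n)$, independent of $k$. Both bounds hold against the natural LP and extend to connectivity between groups of vertices. The proof adapts to LP rounding the way Assadi and Shah avoid paying for a union bound over vertex cuts.

## 1. Introduction

In the *vertex-connectivity survivable network design problem* (VC-SNDP), we are given an undirected $n$-vertex graph with nonnegative edge costs and integer requirements $r(s,t)\le k$. We seek a cheapest subgraph with $r(s,t)$ internally vertex-disjoint $s$–$t$ paths for every pair $s,t$.

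### Previous results

The edge-connectivity version has a 2-approximation [Jai01]. For general VC-SNDP, the best known ratio in terms of $k$ is $O(k^3\log n)$, due to Chuzhoy and Khanna [CK12]. Here $n$ may be replaced by the number of terminals. This was still the state of the art in November 2026 [LMT26]. A ratio of $k^{1/3-\varepsilon}$ is NP-hard under randomized reductions [MZ24].

A better dependence on $k$ was known in special cases:

- When all demands share one endpoint, Nutov [Nut12] obtained $O(k^2)$, and $O(k\log k)$ for uniform requirements.
- When a $k$-connected spanning subgraph is free and selected pairs need one more path, Long, Mahabadi and Tarnawski [LMT26] obtained $O(k+\log n)$.

In *Group EC-SNDP*, each demand asks for edge-disjoint paths between two vertex sets. For polynomially many demands, Chen, Laekhanukit, Liao and Zhang [CLLZ22] obtained the ratio $O(k^3\log k\log^7 n)$. Earlier, Chalermsook, Grandoni and Laekhanukit [CGL15] obtained a polylogarithmic cost ratio while providing an $\Omega(1/\log n)$ fraction of the required connectivity.

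### New results

We treat these problems together. A *demand* is a tuple $(A_i,B_i,U_i,r_i)$, where $A_i,B_i\subseteq V$ are disjoint, $U_i\subseteq V$, and $1\le r_i\le k$ is an integer. It asks for $r_i$ paths from $A_i$ to $B_i$, no two of which share an edge or a vertex of $U_i$.

VC-SNDP is the case $A_i=\{s\}$, $B_i=\{t\}$, $U_i=V\setminus\{s,t\}$. Group EC-SNDP is the case $U_i=\emptyset$.

The natural relaxation minimizes $\langle c,x\rangle=\sum_e c_ex_e$ over $x\in[0,1]^E$. It requires, for each $i$ separately, an $A_i$–$B_i$ flow of value $r_i$ with edge capacities $x$ and capacity 1 on each vertex of $U_i$. This is a linear program of polynomial size. We assume the instance is feasible and write $\mathrm{LP}$ for the optimum.

**Theorem 1.** Consider an instance with $q$ demands, and let $N=|V|+|E|+q$. There are algorithms, running in expected polynomial time, that find:

1. a subgraph satisfying all demands, of expected cost $O(k\log^6N)\cdot\mathrm{LP}$;
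2. for any $\varepsilon\in(0,1]$, a subgraph giving each demand more than $(1-\varepsilon)r_i$ of its paths, of expected cost $O(\varepsilon^{-1}\log^6N)\cdot\mathrm{LP}$.

Thus VC-SNDP has approximation ratio and integrality gap $O(k\log^6n)$. This beats $O(k^3\log n)$ whenever $k=\omega(\log^{5/2}n)$. We claim no improvement for smaller $k$, where the earlier ratio is already polylogarithmic. For Group EC-SNDP with polynomially many demands, Theorem 1 improves the bound of [CLLZ22] for every $k$.

Theorem 1 follows from a rounding theorem whose algorithm does not see the demands. Throughout, a *flow* is a family of positively weighted paths that respects the edge capacities. A path *avoids* $X\subseteq V\cup E$ if none of its edges or vertices, including its ends, is in $X$. For disjoint $A,B\subseteq V$, let $\lambda_y(A,B;X)$ be the maximum value of an $A$–$B$ flow under capacities $y$ whose paths avoid $X$.

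**Theorem 2.** Let $G=(V,E)$ have costs $c\ge0$ and capacities $y\ge0$, and let $N\ge\max\{2,|V|+|E|\}$ be an integer. In time polynomial in $N$ and the input length, one can sample $F\subseteq E$ with
$$\mathbb E[c(F)]=O(\log^6N)\,\langle c,y\rangle$$
such that, for every $A,B,X$ with $\lambda_y(A,B;X)\ge|X|+1$,
$$\Pr[F\text{ has no }A\text{–}B\text{ path avoiding }X]\le N^{-10(|X|+1)}.$$

### The idea and its sources

The ratio of [CK12] is a product of two factors. A factor $k^2$ handles one vertex cut with constant probability, and a factor $k\log n$ pays for a union bound over all cuts.

Assadi and Shah [AS23] removed the same kind of union-bound overhead for connectivity certificates in dynamic streams. They separate two kinds of connections. Those with many alternative routes already fail with probability only $n^{-\Omega(k)}$, without extra repetitions. The others are in the certificate outright, whichever cut is considered.

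We use this principle, but replace their vertex sampling by a construction that accounts for costs. We buy outright a hierarchy of cheap, bounded-degree *backbones*. After $X$ fails, only $O((|X|+1)\log N)$ backbone pieces matter. The remaining connections are sampled, and the probability of missing a given bipartition of the pieces is exponentially small in the flow across it. Scaling the LP solution by $k$ once therefore pays for both the damage caused by $X$ and the union bound.

Several other ideas have precedents:

- Combining Räcke's trees [Räc08] with the rounding of Garg, Konjevod and Ravi [GKR00] comes from [CGL15, CLLZ22]. The latter also bounds the tree capacity destroyed by failed edges and treats surviving components as supernodes.
- Low-degree hierarchies, with a distinction between affected and unaffected components, appear in the vertex-failure oracles of Duan and Pettie [DP20].
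- Our main new tool, Lemma 3, is a capacitated, cost-aware version of the classical depth-first path separator. Its cost analysis uses the ball-packing argument familiar from greedy online Steiner tree [IW91].

Apart from standard facts about flows and cuts, the only result used without proof is Räcke's theorem.

## 2. A cheap separator of bounded degree

Write $\delta_H(Q)$ for the set of edges of $H$ with exactly one end in $Q$, and $\langle c,y\rangle_H=\sum_{e\in E(H)}c_ey_e$.

**Lemma 3.** Let $H$ have $m\ge1$ vertices, costs $c$ and capacities $y$, and let $\tau>0$. In polynomial time one can find a connected subgraph $W$ with nonempty vertex set $Z$, and a partition of $V(H)\setminus Z$, such that:

1. $W$ has maximum degree at most 4;
2. $c(W)\le4(1+\ln m)\langle c,y\rangle_H/\tau$;
3. every part $Q$ satisfies $|Q|\le m/2$ and $y(\delta_{H-Z}(Q))<\tau$.

*Proof.* Call a set $C\subseteq V(H)\setminus Y$ *$\tau$-connected in $H-Y$* if every cut of $H-Y$ that separates two vertices of $C$ has capacity at least $\tau$.

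Define a procedure $\mathrm{Prune}(C,Y)$. While some cut of $H-Y$ of capacity less than $\tau$ separates two vertices of $C$, *record* a side $Q$ of that cut with $|Q|\le m/2$, and replace $C$ by $C\setminus Q$. Each step shrinks $C$ and needs only minimum-cut computations. The returned set is $\tau$-connected in $H-Y$, and it is nonempty if $C$ was nonempty.

Set $Z_0=\emptyset$ and $C_0=\mathrm{Prune}(V(H),\emptyset)$. Choose $z_1\in C_0$, and let $P_1$ be the one-vertex path $z_1$. For $j=1,2,\dots$ do the following.

- Set $Z_j=Z_{j-1}\cup V(P_j)$ and $C_j=\mathrm{Prune}(C_{j-1}\setminus Z_j,\,Z_j)$.
- If $C_j=\emptyset$, stop.
- Otherwise let $P_{j+1}$ be a cheapest path from $z_j$ to $C_j$ in $H_j:=H-Z_{j-1}$. Let $z_{j+1}\in C_j$ be its last vertex and $d_j$ its cost.

Note that deletion lags by one step: $P_{j+1}$ may reuse vertices that first appeared on $P_j$. This path exists because $z_j$ and $C_j$ both lie in $C_{j-1}$, which is $\tau$-connected in $H_j$. Since $C_j\subseteq C_{j-1}\setminus\{z_j\}$, there are at most $m$ iterations. Let $W$ be the union of the paths, which is connected, and let $Z=V(W)$.

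*Degree.* A vertex that first appears on $P_j$ belongs to $Z_j$, so it is absent from $P_{j+2},P_{j+3},\dots$. Each vertex is therefore on at most two paths.

*Cost.* Fix $d>0$ and let $J=\{j:d_j\ge d\}$. Using costs as lengths, define for $j\in J$ and $v\in V(H_j)$
$$\psi_j(v)=\min\{d/2,\ \mathrm{dist}_{H_j}(z_j,v)\}.$$
For $0<\theta<d/2$, the set $\{\psi_j<\theta\}$ separates $z_j$ from $z_{j+1}$. Both vertices are in $C_{j-1}$, so this cut of $H_j$ has capacity at least $\tau$. Integrating over $\theta$ gives
$$\sum_{uv\in E(H_j)}y_{uv}\,|\psi_j(u)-\psi_j(v)|\ge\tau d/2.\tag{1}$$

The balls $\{\psi_j<d/2\}$, for $j\in J$, are pairwise disjoint. Indeed, suppose the balls of $i<j$ meet. Since $H_j\subseteq H_i$, we get $\mathrm{dist}_{H_i}(z_i,z_j)<d$. But $z_j\in C_{j-1}\subseteq C_i$, so this distance is at least $d_i\ge d$.

An edge $e$ contributes to (1) only if it has an end in the ball of $j$. It thus contributes for at most two indices $j$, and at most $c_ey_e$ each time. Hence $|J|\le4\langle c,y\rangle_H/(\tau d)$. It follows that the $i$-th largest $d_j$ is at most $4\langle c,y\rangle_H/(\tau i)$. Summing over $i\le m$ proves item 2.

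*Partition.* The last set $C_j$ is empty, so every vertex outside $Z$ lies in a recorded set. Replace each recorded set $Q$ by $Q\setminus Z$, and write $b(Q)=y(\delta_{H-Z}(Q))$. Deleting vertices does not increase cut capacities. We therefore have a cover of $V(H)\setminus Z$ by sets with $|Q|\le m/2$ and $b(Q)<\tau$.

If two sets $Q,Q'$ of the cover intersect, the standard posimodular inequality for cuts gives
$$b(Q\setminus Q')+b(Q'\setminus Q)\le b(Q)+b(Q')<2\tau.$$
So one of the two can be replaced by its difference with the other, keeping the cover and both bounds. Each replacement reduces the total size of the sets. After polynomially many replacements, the nonempty sets form the required partition. ∎

## 3. Rounding on trees

The lemmas in this section are versions of the rounding in [GKR00, CGL15]. We prove them because we need a success probability proportional to the flow, even when the flow is very small.

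**Lemma 4.** Let $T$ be a tree with at most $m$ nodes, a root $v$, and edge capacities $\kappa$. In polynomial time one can sample a subtree containing $v$ with the following properties.

- Each edge $g$ is included with probability at most $\kappa_g$.
- Let $w\ge0$ be node weights of total 1 such that sending $w_a$ units from $v$ to every node $a$ simultaneously respects $\kappa$. Then the subtree contains a node of positive weight with probability at least $1/(2(1+\ln 2m))$.

*Proof.* Let $\rho(a)$ be the minimum of 1 and the capacities on the $v$–$a$ path. Include $v$. Whenever a node $b$ is included, include each child $a$ and its parent edge independently with probability $\rho(a)/\rho(b)$. Node $a$ is then included with probability $\rho(a)$, which proves the first property.

For the second, set all weights below $1/(2m)$ to zero. At least half the weight remains. Let $\sigma(a)$ be the remaining weight in the subtree rooted at $a$, so that $\sigma(a)\le\rho(a)$. Define
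$$Y=\sum_{a:\,w_a>0}\frac{w_a}{\rho(a)}\,\mathbf 1[a\text{ is included}].$$
Then $\mathbb EY\ge1/2$ and, summing over nodes of positive weight,
$$\mathbb EY^2=\sum_{a,b}\frac{w_aw_b}{\rho(\mathrm{lca}(a,b))}.$$
Fix $a$ with $w_a>0$, and let $a=a_0,\dots,a_\ell=v$ be its path to the root. Then
$$\sum_b\frac{w_b}{\rho(\mathrm{lca}(a,b))}\le1+\sum_{i=1}^{\ell}\frac{\sigma(a_i)-\sigma(a_{i-1})}{\sigma(a_i)}\le1+\ln\frac{\sigma(v)}{\sigma(a)}\le1+\ln2m.$$
Thus $\mathbb EY^2\le(1+\ln2m)\,\mathbb EY$. The claim follows from $\Pr[Y>0]\ge(\mathbb EY)^2/\mathbb EY^2$. ∎

**Lemma 5.** Let $T$ be a tree with $m\ge2$ nodes and capacities $\kappa$, and let $\eta\in(0,1)$. In polynomial time one can sample $K\subseteq E(T)$ with the following properties.

- $\Pr[g\in K]\le O(\log^2m\cdot\log(m/\eta))\,\kappa_g$ for every edge $g$.
- Consider any flow of value $\phi\le1$ between disjoint node sets $A'$ and $B'$. With probability at least $(\phi-\eta)/2$, the set $K$ contains an $A'$–$B'$ path made of edges used by that flow.

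*Proof.* Take a centroid decomposition: remove a node that leaves components of at most half the size, and recurse on the components. Each node $v$ is the centroid of one subtree $T_v$, and each edge lies in $O(\log m)$ of these subtrees.

Let $h=\lceil4(1+\ln2m)\rceil$. For each node $v$ and each $p\in\{1,\frac12,\frac14,\dots\}$ with $p\ge\eta/(2m)$, perform four trials. A trial is *active* with probability $p$. An active trial adds to $K$ the edges of $h$ samples from Lemma 4, applied to $T_v$ with root $v$ and capacities $\kappa/p$. All random choices are independent.

A trial includes an edge $g$ with probability at most $p\cdot h\kappa_g/p=h\kappa_g$. Summing over trials proves the first property.

Now fix a flow. Assign each of its paths to the first centroid $v$ removed from that path. The path then contains $v$ and lies in $T_v$. Let $\phi_v$ be the total weight assigned to $v$. The nodes with $\phi_v<\eta/m$ account for weight at most $\eta$.

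For every other node $v$, there is a permitted $p$ with $p\le\phi_v<2p$. Cut the paths assigned to $v$ at $v$, and divide their weights by $\phi_v$. This gives a unit flow from $v$ to $A'$ and a unit flow from $v$ to $B'$, each respecting $\kappa/p$.

By Lemma 4, an active trial for $(v,p)$ misses all destinations of the first flow with probability at most $e^{-2}$. The same holds for the second flow. With probability at least $1-2e^{-2}>1/2$ the trial reaches a destination of each. It then joins $A'$ to $B'$ using only edges of the original flow.

All four trials for $(v,p)$ therefore fail with probability at most $(1-p/2)^4\le e^{-\phi_v}$. By independence, the overall failure probability is at most $e^{-(\phi-\eta)}$. The claim is trivial if $\phi\le\eta$. Otherwise it follows from $1-e^{-z}\ge z/2$ for $z\in[0,1]$. ∎

To pass from graphs to trees we use the following result. A *decomposition tree* of a graph $H$ with capacities $y$ consists of:

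- a tree $T$ whose leaves are the vertices of $H$;
- a map $\pi:V(T)\to V(H)$ that fixes the leaves;
- for each tree edge $g=ab$, a path $P_g$ in $H$ from $\pi(a)$ to $\pi(b)$, called its *route*.

The capacity $\kappa_g$ is the $y$-capacity of the cut of $H$ given by the leaves on the two sides of $g$.

**Theorem (Räcke [Räc08]).** For a connected graph $H$ with $m\ge2$ vertices and positive capacities $y$, one can compute in polynomial time a distribution over decomposition trees such that, for every edge $e$ of $H$,
$$\mathbb E\Big[\sum_{g:\,e\in P_g}\kappa_g\Big]\le O(\log m)\,y_e.\tag{2}$$

By suppressing nodes of degree two, we may assume that each tree has at most $2m$ nodes.

## 4. Proof of Theorem 2

### 4.1 Setup

We first reduce to vertex failures. Subdivide every edge $e$, giving both halves cost $c_e$ and capacity $y_e$. The failure of $e$ becomes the failure of its subdivision vertex, and we output $e$ if both halves are bought. This doubles $\langle c,y\rangle$. Delete edges of capacity zero, and add isolated vertices until there are exactly $N$ vertices.

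From now on, $G$ is a simple graph on $N$ vertices with positive capacities, and $X\subseteq V$.

Let $\alpha=O(\log N)$ bound the factor in (2) for graphs with at most $N^2$ vertices. Set
$$L=\lfloor\log_2N\rfloor+1,\qquad\tau=\frac1{2(1+\alpha)L},\qquad\eta=\frac1{4N^2L}.$$

### 4.2 The algorithm

**The hierarchy.** We build a rooted tree of vertex sets, called *clusters*, with root $V$. For a cluster $\Gamma$, apply Lemma 3 to $G[\Gamma]$ with threshold $\tau$. This gives a *backbone* $W_\Gamma$ with vertex set $Z_\Gamma$, and a partition of the *interior* $I_\Gamma=\Gamma\setminus Z_\Gamma$. The parts are the children of $\Gamma$.

Sizes at least halve from parent to child, so there are at most $L$ levels. Clusters on the same level are disjoint. The sets $Z_\Gamma$ partition $V$.

**Local graphs.** For each cluster $\Gamma$, start with $G[I_\Gamma]$. For every edge $uv$ of $G$ with $u\in I_\Gamma$ and $v\notin I_\Gamma$, add a new degree-one vertex, called a *port*. Join it to $u$ by a copy of $uv$ with the same cost and capacity. This port *represents* $v$, and vertices of $I_\Gamma$ represent themselves.

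The connected components of the resulting graph that contain an edge are the *local graphs* of $\Gamma$. Each has at most $N^2$ vertices. There are at most $NL$ local graphs in total, because each contains a vertex of its cluster's interior. Each edge of $G$ has at most two copies per level, and hence at most $2L$ copies in total.

**Purchases.** Buy all backbones. Then perform $120NL$ independent *rounds*. Each round consists of the following mutually independent experiments.

- For each edge $e$ of $G$, buy $e$ with probability $\min\{1,y_e/N\}$.
- For each local graph $H$, sample a decomposition tree from Räcke's distribution. Apply Lemma 5 to it with capacities $\kappa/N$ and parameter $\eta$. For every selected tree edge, buy the edges of $G$ corresponding to its route.

Let $F$ be the set of bought edges. The algorithm runs in polynomial time.

### 4.3 Cost

By Lemma 3, the backbones cost at most
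$$4L(1+\ln N)\langle c,y\rangle/\tau=O(\log^4N)\langle c,y\rangle.$$

Let $\beta=O(\log^3N)$ bound the factor in Lemma 5 for our trees. By (2), one experiment on a local graph $H$ has expected cost at most
$$\frac\beta N\,\mathbb E\Big[\sum_g\kappa_g\,c(P_g)\Big]\le\frac{\alpha\beta}N\langle c,y\rangle_H.$$
All rounds together thus have expected cost at most
$$120L\,(1+2L\alpha\beta)\,\langle c,y\rangle=O(\log^6N)\langle c,y\rangle.$$

### 4.4 The structure left by a failure

Fix $A,B,X$ with $\lambda_y(A,B;X)\ge f$, where $f=|X|+1$. Some vertex lies outside $X$, so $f\le N$. Nothing defined in this subsection depends on the random choices.

Call a cluster *affected* if it is the root or it meets $X$. Ancestors of affected clusters are affected, and there are at most $fL$ affected clusters. Let
$$Z^*=\bigcup_{\Gamma\text{ affected}}Z_\Gamma,$$
so that $X\subseteq Z^*$.

For an affected cluster $\Gamma$, define:

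- its *region* $R_\Gamma$, the union of its unaffected children;
- $D_\Gamma$, the set of edges joining two different children of $\Gamma$, at least one of which is affected.

The regions partition $V\setminus Z^*$. Indeed, a vertex is outside $Z^*$ exactly when it lies in an unaffected cluster. It then belongs to the region of the parent of the highest such cluster, and to no other region.

The sets $D_\Gamma$ are pairwise disjoint, because $\Gamma$ is the lowest cluster containing both ends of any edge of $D_\Gamma$. Let $D$ be their union. By item 3 of Lemma 3, each affected child contributes capacity less than $\tau$, so
$$y(D)\le fL\tau=\frac f{2(1+\alpha)}.\tag{3}$$

**Claim 6.** Every edge between two different regions lies in $D$.

*Proof.* Let $uv$ be such an edge, and let $\Lambda$ be the lowest cluster containing both ends. Every unaffected cluster lies inside a single region, so $\Lambda$ is affected. Since $u,v\notin Z^*$, they lie in children of $\Lambda$, and these children are different. If both were unaffected, $u$ and $v$ would both lie in $R_\Lambda$. Hence $uv\in D_\Lambda$. ∎

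A *piece* is a connected component of $W_\Gamma-X$ for an affected cluster $\Gamma$. The backbones are vertex-disjoint and connected, and they have maximum degree at most 4. So the number of pieces is at most $fL+3|X|\le4fL$.

Call the vertices of $M=(Z^*\cup A\cup B)\setminus X$ *marked*. A *split* is a partition $(S,S')$ of $M$ such that $A\setminus X\subseteq S$, $B\setminus X\subseteq S'$, and each piece lies entirely on one side. A split is determined by the sides of the pieces, so
$$\text{there are at most }2^{4fL}\text{ splits.}\tag{4}$$

An edge set *bridges* a split if it contains an $S$–$S'$ path avoiding $X$.

**Claim 7.** If $F$ has no $A$–$B$ path avoiding $X$, then some split is not bridged by $F$.

*Proof.* Let $S$ be the set of marked vertices reachable from $A\setminus X$ in $(V,F)-X$. It contains no vertex of $B$. Since $F$ contains all backbones, each piece is contained in $S$ or disjoint from it. Thus $(S,M\setminus S)$ is a split, and $F$ does not bridge it. ∎

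### 4.5 Bridging one split

**Lemma 8.** For every fixed split $(S,S')$, the edges bought in one round fail to bridge it with probability at most $e^{-f/(8N)}$.

*Proof.* We distribute a flow across the split among the experiments of the round, and then bound the success probability of each experiment.

*Step 1: cutting the flow into local segments.* Take an $A$–$B$ flow of value exactly $f$ that avoids $X$. Discard the paths that use an edge of $D$, losing at most $y(D)$.

Each remaining path starts in $S$ and ends in $S'$. It therefore contains a subpath from $S$ to $S'$ with no marked internal vertex. Keep one such *segment* from each path, with the same weight. The segments respect $y$.

Let $\phi_e$ be the weight of the segments that consist of the single edge $e$.

Any other segment has internal vertices. These are unmarked and outside $X$, so they are outside $Z^*$. By Claim 6 they all lie in one region $R_\Gamma$, and each end of the segment lies in $R_\Gamma\cup Z^*$.

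An end in $Z^*$ cannot lie in $I_\Gamma$. Otherwise it would lie in an affected child of $\Gamma$, and the segment's edge at that end would belong to $D_\Gamma$. We can therefore replace each end in $Z^*$ by the port of its edge. This *lifts* the segment to a path in a local graph of $\Gamma$.

Let $\phi_H$ be the total weight lifted to $H$. The lifted paths respect the capacities of $H$, and
$$\sum_e\phi_e+\sum_H\phi_H\ge f-y(D).\tag{5}$$
Here and below, $H$ ranges over the local graphs of affected clusters.

*Step 2: single edges.* If $\phi_e>0$, buying $e$ bridges the split. Since $\phi_e\le\min\{y_e,N\}$, the experiment for $e$ bridges the split with probability at least $\phi_e/N$.

*Step 3: local graphs.* Let $H$ be a local graph of an affected cluster $\Gamma$, and let $D_H=D_\Gamma\cap E(H)$. Let $A'$ and $B'$ be the sets of first and last vertices of the paths lifted to $H$. They represent vertices of $S$ and $S'$, respectively, so they are disjoint.

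We first show that *every $A'$–$B'$ path in $H-D_H$ bridges the split when mapped back to $G$.* Consider the set of vertices of $H$ that lie in $R_\Gamma$ or are ports attached to $R_\Gamma$. This set contains $A'\cup B'$, and every edge of $H$ leaving it is in $D_H$. So the path stays inside it. Ports have degree one, so all internal vertices of the path lie in $R_\Gamma$, which is disjoint from $X$. The ends represent vertices of $S$ and $S'$, which are also outside $X$. This proves the assertion.

Now sample the decomposition tree $T$ of $H$. Replace each lifted path by the path in $T$ between the same two vertices. The tree path uses an edge $g$ only if the lifted path crosses the cut defining $\kappa_g$. We thus obtain a flow of value $\phi_H$ in $T$ that respects $\kappa$.

Call a tree edge *dead* if its route uses an edge of $D_H$. By (2), the dead edges have expected total capacity at most $\alpha\,y(D_H)$. Discard all tree paths that contain a dead edge. The remaining flow has value $\phi'_H\le f\le N$, and
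$$\mathbb E\,\phi'_H\ge\phi_H-\alpha\,y(D_H).$$

Condition on the tree, and apply Lemma 5 to this flow divided by $N$. With probability at least $(\phi'_H/N-\eta)/2$, the selected tree edges contain an $A'$–$B'$ path with no dead edge. The routes of its edges form an $A'$–$B'$ walk in $H-D_H$, and this walk contains a path. Averaging over the tree, the experiment for $H$ bridges the split with probability at least
$$\frac12\left(\frac{\phi_H-\alpha\,y(D_H)}N-\eta\right).$$

*Step 4: summing.* We have $\sum_Hy(D_H)=y(D)$, and there are at most $NL$ local graphs. By (3) and (5), the success probabilities of all experiments in the round sum to at least
$$\frac{f-(1+\alpha)\,y(D)-N^2L\eta}{2N}\ \ge\ \frac{f/2-1/4}{2N}\ \ge\ \frac f{8N}.$$
The experiments are independent, so they all fail with probability at most $e^{-f/(8N)}$. ∎

By Lemma 8, all $120NL$ rounds fail to bridge a fixed split with probability at most $e^{-15fL}$. Claim 7 and (4) now give
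$$\Pr[F\text{ has no }A\text{–}B\text{ path avoiding }X]\le2^{4fL}e^{-15fL}\le2^{-10fL}\le N^{-10f}.$$
This proves Theorem 2. ∎

## 5. Proof of Theorem 1

We prove part 2 first. Let $x$ be an optimal LP solution, and apply Theorem 2 with $y=x/\varepsilon$. The expected cost of $F$ is $O(\varepsilon^{-1}\log^6N)\cdot\mathrm{LP}$.

Fix a demand $i$ and a set $X\subseteq U_i\cup E$ with $|X|\le(1-\varepsilon)r_i$. Each element of $X$ carries at most one unit of the LP flow for demand $i$. Hence
$$\lambda_y(A_i,B_i;X)\ge\frac{r_i-|X|}{\varepsilon}\ge r_i\ge|X|+1,$$
where the last step holds because $|X|<r_i$ and both are integers. So Theorem 2 applies. The probability that, for some such $i$ and $X$, the set $F$ has no $A_i$–$B_i$ path avoiding $X$ is at most
$$q\sum_{j\ge0}N^j\,N^{-10(j+1)}\le2N^{-9}\le\tfrac12.$$

By Menger's theorem, the maximum number of $A_i$–$B_i$ paths in $F$ that pairwise share no element of $U_i\cup E$ equals the minimum size of a subset of $U_i\cup E$ meeting all $A_i$–$B_i$ paths in $F$. Thus, with probability at least $1/2$, every demand receives more than $(1-\varepsilon)r_i$ paths.

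We check this condition by maximum-flow computations and resample until it holds. The expected number of attempts is at most two, and conditioning on success at most doubles the expected cost. This proves part 2.

For part 1, take $\varepsilon=1/k$. Each demand receives more than $r_i-r_i/k\ge r_i-1$ paths, and therefore at least $r_i$. ∎
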